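\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}
\title[Nonradial solutions without oddness]{A sharp criterion for nonradial solutions of scalar field equations without oddness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the equation $-\Delta u+u=f(u)$ in $\R^N$, $N\geq2$, where $f$ is a subcritical $C^1$-function which is $O(|u|^{1+\sigma})$ at $0$. We prove that it has a nonradial solution vanishing at infinity if and only if $\int_0^s(f(t)-t)\,\mathrm{d}t$ is positive for some $s>0$ and for some $s<0$. In that case there are infinitely many solutions whose symmetry group is trivial. Neither oddness of $f$ nor nondegeneracy of the ground states is required.
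\end{abstract}
\maketitle

\section{Introduction}

Let $N\geq2$. We study classical solutions of the problem
\begin{equation}\label{P}
\begin{cases}
-\Delta u+u=f(u)&\text{in }\R^N,\\
u(x)\to0&\text{as }|x|\to\infty.
\end{cases}
\end{equation}
Put $F(s):=\int_0^sf(t)\,\mathrm{d}t$ and $G(s):=F(s)-s^2/2$. Our hypotheses are these:
\begin{enumerate}
\item[(H1)] $f\in C^1(\R)$, and $f(s)=O(|s|^{1+\sigma})$ as $s\to0$, for some $\sigma>0$.
\item[(H2)] If $N\geq3$ then $\limsup_{|s|\to\infty}sf(s)|s|^{-2N/(N-2)}\leq0$. If $N=2$ then $\limsup_{|s|\to\infty}sf(s)\e^{-as^2}\leq0$ for every $a>0$.
\item[(H3)] There are $s^-<0<s^+$ with $G(s^-)>0$ and $G(s^+)>0$.
\end{enumerate}
They impose no relation between the values of $f$ on the two half-lines. For instance, $f$ may be a different sum of subcritical superlinear powers on each of them, with leading term of the sign of $s$. By (H1), solutions of \eqref{P} decay exponentially and have finite energy.

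We call a function $u$ \emph{asymmetric} if the identity is the only isometry $\Theta$ of $\R^N$ with $|u\circ\Theta|=|u|$. These are our results.

\begin{theorem}\label{thm:existence}
If \emph{(H1)--(H3)} hold, then \eqref{P} has a sequence of asymmetric sign changing solutions $u_n$ with $\|\nabla u_n\|_{L^2}\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:converse}
If \emph{(H1)} holds and \emph{(H3)} fails, then every nontrivial solution of \eqref{P} has one sign and is radially symmetric about some point.
\end{theorem}

Under (H1) and (H2) there are therefore only two possibilities, and (H3) decides between them. Either all solutions are radial, or infinitely many have no symmetry at all.

Solutions of one sign are radial by the theorem of Gidas, Ni and Nirenberg \cite{GNN,LN}. Berestycki and Lions found infinitely many radial solutions for odd $f$, and asked about the existence and the number of nonradial ones \cite[Section~10.8]{BL2}. The answers known to us are of two kinds.

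Those of the first kind assume that $f$ is odd. They begin with Bartsch and Willem \cite{BW} for $N=4$ and $N\geq6$, and Lorca and Ubilla \cite{LU} for $N=5$. General odd nonlinearities were treated by Mederski \cite{M} for $N\geq4$, see also \cite{JL}, and multiplicity for $N=5$ by Ji and Luo \cite{JiLuo}. The case $N=3$ is the subject of the recent preprint \cite{3D}. That preprint also reports a theorem of Jing, Liu and Liu covering every $N\geq2$, which we know only from there.

Those of the second kind assume that a ground state is nondegenerate. Musso, Pacard and Wei \cite{MPW} constructed solutions invariant under $D_k\times O(N-2)$, where $D_k$ is a dihedral group. Ao, Musso, Pacard and Wei \cite{AMPW} obtained solutions without symmetry for the cubic equation in the plane. Nondegeneracy is known only for special classes of nonlinearities.

Theorem~\ref{thm:existence} needs neither oddness nor nondegeneracy, and it removes all symmetry in every dimension. Theorem~\ref{thm:converse} shows that its hypothesis (H3) is optimal. On the other hand, several results of the first kind allow $f$ to be merely continuous, and our proof does not reach that case.

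Our solutions consist of many bumps, placed along the edges of a large network in mechanical equilibrium. Bumps of equal sign attract each other, so they form the edges under tension. Bumps of alternating signs repel each other, so they form the edges under compression. This picture, and the planar network from which we start, come from \cite{MPW,AMPW}, and balanced graphs go back to Kapouleas \cite{K}. Alternating chains of two unrelated nondegenerate profiles were used in tubular domains by Ackermann, Clapp and Pacella \cite{ACP}.

Three further ingredients are needed. First, we embed the ground states of each sign in a curve of radial functions which solve the equation up to a scalar defect, and we deduce from minimality that the defect changes sign. This replaces nondegeneracy. Other substitutes, for singularly perturbed problems, may be found in \cite{BJ,D}. Second, we cannot know which zero of the defect a bump will select, so the strength of each interaction is known only up to a bounded factor. We use networks whose tensions are so unequal that these factors do not matter, see \eqref{unequal}. Third, we construct such networks which are not contained in any hyperplane.

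Section~\ref{sec:prel} provides the networks and the curves of profiles. In Section~\ref{sec:inter} we compute the forces between the bumps. In Section~\ref{sec:proof} we solve the resulting finite dimensional problem and prove both theorems.

\section{Preliminaries}\label{sec:prel}

\subsection{Networks in equilibrium}

Take a finite connected graph, and orient each edge $e$ from a vertex $e^-$ to a vertex $e^+$. For vectors $w_v\in\R^N$ indexed by the vertices, and $\Phi_e\in\R^N$ indexed by the edges, set
\[
(dw)_e:=w_{e^+}-w_{e^-},\qquad(d^*\Phi)_v:=\sum_{e^+=v}\Phi_e-\sum_{e^-=v}\Phi_e.
\]
These operators are adjoint to each other. A \emph{network} consists of points $p_v\in\R^N$, lengths $\lambda_e\geq0$, unit vectors $\nu_e$ and tensions $T_e\in\R$, not all zero, such that
\begin{equation}\label{net}
dp=\lambda\nu,\qquad d^*(T\nu)=0.
\end{equation}
Products are taken edge by edge. Pairing the second equation with $p$ gives
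\begin{equation}\label{virial}
\sum_eT_e\lambda_e=0.
\end{equation}
Let $\mathfrak k$ be the space of Killing fields $X(x)=a+Bx$, with $B$ skew-symmetric. The network is \emph{nondegenerate} if all solutions $(w,\dot\nu,\dot T)$ of
\begin{equation}\label{linnet}
dw=\lambda\dot\nu,\qquad d^*(\dot T\nu+T\dot\nu)=0,\qquad\dot\nu_e\perp\nu_e,
\end{equation}
are \emph{trivial}, that is, of the form $(X(p),B\nu,cT)$ with $X\in\mathfrak k$ and $c\in\R$. It is \emph{spanning} if the $p_v$ do not lie in an affine hyperplane. In that case the trivial solutions form a space of dimension $\dim\mathfrak k+1$. So being spanning and nondegenerate is an open condition.

\begin{lemma}\label{lem:M}
Given a spanning nondegenerate network, define
\[
\mathcal M(q,\mu,S,\theta,X):=\bigl(dq-(\lambda+\theta T)\mu,\ d^*(S\mu)-X(p)\bigr)
\]
for $q-p\perp\{Y(p)\mid Y\in\mathfrak k\}$, $|\mu_e|=1$, $S-T\perp T$, $\theta\in\R$ and $X\in\mathfrak k$.
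\begin{enumerate}
\item[(a)] The derivative of $\mathcal M$ at its zero $(p,\nu,T,0,0)$ is invertible.
\item[(b)] For $\lambda'$ near $\lambda$ there are $(q,\mu,S,\theta)$, smooth in $\lambda'$ and equal to $(p,\nu,T,0)$ at $\lambda$, with $dq=(\lambda'+\theta T)\mu$ and $d^*(S\mu)=0$. Moreover,
\[
\theta=-|T|^{-2}\langle T,\lambda'-\lambda\rangle+O(|\lambda'-\lambda|^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Domain and target have the same dimension. An element of the kernel satisfies $dw=\lambda\dot\nu+\dot\theta T\nu$ and $d^*(\dot T\nu+T\dot\nu)=X(p)$. Pairing the first equation with $T\nu$ gives $\dot\theta=0$. Pairing the second with $X(p)$ gives
\[
|X(p)|^2=\sum_eT_e(dw)_e\cdot B\nu_e=\langle w,Bd^*(T\nu)\rangle=0.
\]
So $X=0$, and (a) follows from nondegeneracy and the two normalizations.

For (b) replace $\lambda$ by $\lambda'$ in $\mathcal M$ and use the implicit function theorem. Since $(dq)_e$ is parallel to $\mu_e$, we have $\langle X(p),X(q)\rangle=\langle S\mu,B\,dq\rangle=0$. As $q$ is close to $p$, this forces $X=0$. The formula for $\theta$ results from pairing the first equation with $T\nu$.
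\end{proof}

A network is \emph{admissible} if it is spanning and nondegenerate, all $\lambda_e$ and $T_e$ are nonzero, its segments meet only at common vertices, every vertex has at least three edges, and any two edges at a vertex form an angle larger than $\pi/3$.

\begin{proposition}\label{prop:net}
For every $M>0$ there is an admissible network in $\R^N$ with
\begin{equation}\label{unequal}
\Bigl|\sum_eT_e\lambda_e\log|T_e|\Bigr|>2M\sum_e|T_e|\lambda_e.
\end{equation}
\end{proposition}

\begin{proof}
We use some notions from rigidity theory, cf.\ \cite{CW}. If all $\lambda_e$ are positive, $w$ is called a \emph{flex} if $(dw)_e\perp\nu_e$ for all $e$. On flexes we set
\[
Q(w,\tilde w):=\sum_eT_e\lambda_e^{-1}(dw)_e\cdot(d\tilde w)_e.
\]
Killing fields lie in the radical of $Q$. The range of $\dot T\mapsto d^*(\dot T\nu)$ is the orthogonal complement of the flexes. Hence $w$ occurs in a solution of \eqref{linnet} exactly when it lies in the radical. For linear forms $\psi,\tilde\psi$ vanishing on the radical we write $Q^*(\psi,\tilde\psi):=\tilde\psi(w)$, where $Q(w,\cdot)=\psi$.

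\smallskip
\emph{Step 1. A planar network.} Let $k\geq8$ be a multiple of $4$, $s:=\sin(\pi/k)$ and $\omega:=\e^{2\pi\mathrm{i}/k}$. In $\R^2=\mathbb C$ take the inner polygon with vertices $\omega^j$, the outer polygon with vertices $2\omega^j$, and the spokes from $\omega^j$ to $2\omega^j$. Give their edges the tensions $1$, $-1$ and $2s$, respectively. Then \eqref{net} holds. We call this network the \emph{base}. Each vertex has three pairwise nonparallel edges, so $d^*(\dot T\nu)=0$ only if $\dot T$ is a multiple of $T$. The smallest angle is $\pi/2-\pi/k>\pi/3$. The two sums in \eqref{unequal} are $2sk\log(2s)$ and $8sk$. We fix $k$ so large that \eqref{unequal} holds.

Regard the base as a network in $\R^N$. A flex consists of a planar flex $w'$ and arbitrary real functions $w^3,\dots,w^N$ on the vertices, and $Q$ splits accordingly into a form $Q_0$ and $N-2$ copies of a form $Q_1$.

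A planar flex rotates each edge at some rate. Let $t_j,t_j',t_j''$ be the rates of the $j$th spoke, inner side and outer side. Going around a trapezoid we find
\[
t_j\omega^j-t_{j+1}\omega^{j+1}+(2t_j''-t_j')(\omega^{j+1}-\omega^j)=0,
\]
so $t_j=t_{j+1}$. After subtracting a rotation, $w'$ takes the same value $w_j'$ at both ends of the $j$th spoke, and $Q_0(w',w')=\frac1{4s}\sum_j|w'_{j+1}-w'_j|^2$. Thus $Q_0\geq0$, and its radical consists of the planar Killing fields. This proves the proposition for $N=2$.

Let $N\geq3$. On the Fourier mode $j\mapsto\omega^{mj}$, with $m$ taken modulo $k$, the matrix of $Q_1$ in the inner and outer amplitudes is a positive multiple of
\[
\begin{pmatrix}1+\gamma_m&-1\\-1&1-\gamma_m/2\end{pmatrix},\qquad\gamma_m:=\frac{\sin^2(\pi m/k)}{s^2}.
\]
The determinant is $\gamma_m(1-\gamma_m)/2$. Hence the radical of $Q_1$ has dimension three and consists of the affine functions. If $m\neq0,\pm1$, then $\gamma_m\geq4\cos^2(\pi/k)>2$, and the first entry of the inverse matrix is $(\gamma_m-2)/(\gamma_m(\gamma_m-1))>0$. Denote the inner vertices $1,\mathrm{i},-1,-\mathrm{i}$ by $a_0,\dots,a_3$, and put $\varphi(w^j):=\sum_i(-1)^iw^j_{a_i}$. This form involves only inner amplitudes with $m\equiv2\pmod4$. Therefore
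\[
c_0:=Q_1^*(\varphi,\varphi)>0.
\]

\smallskip
\emph{Step 2. A spanning network.} Add the vertices $z_j:=\frac12\be_j$, $3\leq j\leq N$, where $\be_j$ is the $j$th coordinate vector. Add a \emph{leg} from each $a_i$ to each $z_j$, and a \emph{tie} between $z_j$ and $z_l$ for $j\neq l$. All new edges have tension $0$, and $Q$ still denotes the form of the base. For a flex $w$ of the base put
\[
\psi_j(w):=\sum_i(-1)^iw_{a_i}\cdot(z_j-a_i)=:\psi(w')+\tfrac12\varphi(w^j).
\]
These forms vanish on Killing fields. The matrix $Q^*(\psi_j,\psi_l)=Q_0^*(\psi,\psi)+\frac14c_0\delta_{jl}$ is positive definite.

We claim that the new network is nondegenerate. Let $(w,\dot\nu,\dot T)$ solve \eqref{linnet}. The equation at $z_j$ shows that $\dot T=0$ on the ties, and that $\dot T=(-1)^it_j|z_j-a_i|$ on the legs, for some $t_j\in\R$. Pairing the equation on the base with its flexes gives $Q(w,\cdot)=\sum_jt_j\psi_j$. The conditions $(w_{z_l}-w_{a_i})\perp(z_l-a_i)$ give $\psi_l(w)=0$ for all $l$. So all $t_j$ vanish. After subtracting a trivial solution we have $w=0$ and $\dot T=0$ on the base. The legs now give $w_{z_j}\perp\be_1,\be_2,\be_j$, and the ties give $w_{z_j}\cdot\be_l=-w_{z_l}\cdot\be_j$. Thus $w$ is an infinitesimal rotation of $\R^{N-2}$, which proves the claim.

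\smallskip
\emph{Step 3. Nonzero tensions.} Take a flex $w$ of the base with $Q(w,\cdot)=\sum_j\psi_j$. Then $\varphi(w^l)=c_0/2$ for all $l$. Set $w_{z_j}:=0$, and write $dw=\dot\lambda\nu+\lambda\dot\nu$ with $\dot\nu_e\perp\nu_e$. Let $\dot T:=(-1)^i|z_j-a_i|$ on the legs and $\dot T:=0$ on the ties. By the choice of $w$ we can define $\dot T$ on the base so that $d^*(\dot T\nu+T\dot\nu)=0$.

Apply Lemma~\ref{lem:M}(b) with $\lambda'=\lambda+\varepsilon\dot\lambda$. Since $\langle T,\dot\lambda\rangle=0$, the derivative of $(q,\mu,S)$ at $\varepsilon=0$ differs from $(w,\dot\nu,\dot T)$ by a trivial solution. Such a solution changes neither $\dot T$ on the legs nor $\varphi(w^l)$. So the legs acquire the tensions $(-1)^i|z_j-a_i|\varepsilon+O(\varepsilon^2)$.

For $l\geq3$, $l\neq j$, consider the $\be_l$-component of $d^*(S\mu)=0$ at $z_j$. The legs contribute $-\varepsilon^2\varphi(w^l)+O(\varepsilon^3)$. The tension of the tie to $z_l$ has the coefficient $\pm2^{-1/2}+O(\varepsilon)$, and those of the other ties have coefficients $O(\varepsilon)$. Hence each tie has a tension of absolute value $2^{-1/2}c_0\varepsilon^2+O(\varepsilon^3)$. For small $\varepsilon>0$ the network now has all the required properties, except for the bound on the angles.

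\smallskip
\emph{Step 4. The angles.} Let $e,e'$ be edges oriented away from a vertex $v$, with $T_{e'}/T_e=O(\varepsilon)$. We \emph{slide $e'$ along $e$} as follows. Attach both edges to a new vertex $v'$ with $p_{v'}=p_v$. Join $v$ to $v'$ by an edge $e''$ of length $0$, with
\[
T_{e''}\nu_{e''}=T_e\nu_e+T_{e'}\nu_{e'},\qquad\nu_{e''}=\nu_e+O(\varepsilon).
\]
The result is nondegenerate. Indeed, in \eqref{linnet} we have $w_{v'}=w_v$, the equation at $v'$ determines $(\dot\nu_{e''},\dot T_{e''})$, and the sum of the equations at $v$ and $v'$ is the former equation at $v$. Now increase $\lambda_{e''}$ by a very small $\varepsilon'>0$ and use Lemma~\ref{lem:M}(b). The edge $e''$ gets the length $\varepsilon'(1-T_{e''}^2/|T|^2)+O(\varepsilon'^2)>0$.

By equilibrium at $v'$, the edges $e,e',e''$ lie in a plane through $p_v$. So no intersection is created, provided that the other edges at $v$ were not parallel to the span of $\nu_e$ and $\nu_{e'}$. The angles at $v'$ exceed $\pi/3$ for small $\varepsilon$, provided that $|\nu_e\cdot\nu_{e'}|$ stays below a constant smaller than $1/2$.

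At each $z_j$ slide the ties, one at a time, along the leg to $a_0$. At each $a_i$ slide the legs along one of the inner sides. Each time $e''$ takes over the role of $e$. The first proviso is clear from the positions in Step~2. Up to $O(\varepsilon)$, the scalar products in the second one are $1/\sqrt{10}$ and $2s/\sqrt5$. At $z_j$ four edges remain, whose angles have cosines close to $1/5$ or $-3/5$. At $a_i$ three edges remain, with nearly the angles of the base. So the final network is admissible. Inequality \eqref{unequal} persists because $t\log|t|$ is continuous.
\end{proof}

\subsection{Ground states and curves of profiles}

We assume (H1)--(H3) until the proof of Theorem~\ref{thm:converse}. If $G'(s_0)<0$ for some $s_0>s^+$, we replace $G'$ on $[s_0,\infty)$ by a bounded negative $C^1$-continuation. By the maximum principle, solutions of the modified problem stay below $s_0$. We do likewise on the negative half-line. So we may assume that (H2) holds with $|sf(s)|$ in place of $sf(s)$. Fix $\delta>0$ such that $|f'|\leq1/2$ on $[-\delta,\delta]$.

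Let $\Gamma$ be the fundamental solution of $-\Delta+1$, and let $\Psi(r):=-\Gamma'(r)$. We recall that $\Gamma>0$, $\int\Gamma=1$, $\e^r\Gamma(r)\to0$ as $r\to\infty$, and $\Psi(r)\leq C(1+r^{1-N})\e^{-r}$. Moreover, $\Psi$ is a decreasing diffeomorphism of $(0,\infty)$, and $(\log\Psi)'\to-1$ at infinity.

\begin{lemma}\label{lem:conv}
Let $1<\tau'<\tau$ and $|H(x)|\leq\e^{-\tau|x|}$. Then $|\nabla\Gamma|*|H|\leq C\e^{-|x|}$. If $H$ is radial and $A:=\int\e^{x\cdot\be_1}H$, then
\[
|\Gamma*H-A\Gamma|+|\nabla\Gamma*H-A\nabla\Gamma|\leq C\e^{-\tau'|x|}\qquad\text{for }|x|\geq1.
\]
\end{lemma}

\begin{proof}
The first claim follows from $|x-y|+\tau|y|\geq|x|+(\tau-1)|y|$. If $\Delta v=v$ in a ball centered at $0$, the mean of $v$ over a concentric sphere is $v(0)$ times the mean of $\e^{y\cdot\be_1}$. Apply this to $\Gamma(x-y)$ and $\nabla\Gamma(x-y)$ for $|y|<|x|$. The integrals over $|y|>|x|$ contribute $O(\e^{-\tau'|x|})$.
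\end{proof}

Set
\[
J(u):=\int\tfrac12|\nabla u|^2-G(u),\qquad P(u):=\int\tfrac{N-2}2|\nabla u|^2-NG(u),
\]
and $J_0:=\inf\{J(u)\mid u\in H^1(\R^N)\smallsetminus\{0\},\ u\geq0,\ P(u)=0\}$. We need two known facts.
\begin{itemize}
\item A positive solution of \eqref{P} is radial about some point, and its radial derivative is negative away from that point \cite{GNN,LN}.
\item The infimum $J_0$ is attained by a positive radial solution of \eqref{P}. This follows from \cite{BL1} for $N\geq3$ and \cite{BGK} for $N=2$, together with \cite{JT}, applied to the odd extension of $f|_{[0,\infty)}$.
\end{itemize}
Let $K^+$ be the set of positive radial solutions with $J=J_0$, and let $K^-$ be the analogous set of negative solutions. We write $C_0^1$ for the space of $C^1$-functions which vanish at infinity together with their gradient.

\begin{lemma}\label{lem:compact}
The sets $K^\pm$ are compact in $C_0^1\cap H^1(\R^N)$.
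\end{lemma}

\begin{proof}
This is standard, cf.\ \cite{BJ}. For $U\in K^+$, the Pohozaev identity $P(U)=0$ gives $\int|\nabla U|^2=NJ_0$. We have $U(0)>\delta$, so $U(\rho_U)=\delta$ for a unique $\rho_U>0$. The function $\frac12U'^2+G(U)$ decreases to $0$. Hence $-U'\geq U/\sqrt2$ on $[\rho_U,\infty)$, and $NJ_0\geq c\delta^2\rho_U^{N-1}$. So $\rho_U$ is bounded, the decay is uniformly exponential, and $K^+$ is bounded in $H^1$.

Next we bound $K^+$ in $L^\infty$. For $N=2$ this follows from the Trudinger inequality. For $N\geq3$ put $2^*:=2N/(N-2)$. We have $f(U)\leq\varepsilon U^{2^*-1}+C_\varepsilon U$ for every $\varepsilon>0$. Testing with $U^{2^*-1}$ bounds $U$ in $L^{(2^*)^2/2}$, and a bootstrap gives the claim. Compactness now follows from elliptic estimates.
\end{proof}

Fix $\rho$ such that $|U|<\delta$ for $|x|\geq\rho$ and all $U\in K^+\cup K^-$. Fix a smooth radial function $\chi\geq0$, $\chi\not\equiv0$, supported in $\{\rho<|x|<\rho+1\}$.

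\begin{lemma}\label{lem:linear}
Let $U\in K^\pm$, $b\in\R$ and $c\in\R^N$. If $\phi$ is bounded and
\begin{equation}\label{aug}
-\Delta\phi+\phi-f'(U)\phi=(b+c\cdot x)\chi,\qquad\phi(0)=0,\quad\nabla\phi(0)=0,
\end{equation}
then $\phi=0$, $b=0$ and $c=0$.
\end{lemma}

\begin{proof}
Let $U>0$. By the maximum principle $\phi$ decays exponentially. Testing with $\nabla U$ gives $c\int\chi\,x\cdot\nabla U=0$, so $c=0$. The spherical mean $\bar\phi$ vanishes on $[0,\rho]$ by uniqueness for the radial initial value problem. If $b\neq0$, the maximum principle and Hopf's lemma in $\{|x|>\rho\}$ give $\bar\phi'(\rho)\neq0$, which is absurd. So $b=0$ and $\bar\phi=0$.

Let $h(r)$ be the coefficient of $\phi$ along a spherical harmonic with eigenvalue $\Lambda\geq N-1$. With $v:=-U'>0$ we have
\[
\bigl(r^{N-1}(h'v-hv')\bigr)'=(\Lambda-N+1)r^{N-3}hv.
\]
If $\Lambda>N-1$, integration over a maximal interval on which $h\neq0$ gives a contradiction, so $h=0$. If $\Lambda=N-1$, then $h$ is a multiple of $v$. Thus $\phi=a\cdot\nabla U$ and $0=\nabla\phi(0)=U''(0)a$. Finally $NU''(0)=-G'(U(0))\neq0$, since $U$ is not constant.
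\end{proof}

The next result takes the place of nondegeneracy.

\begin{proposition}\label{prop:curve}
There are compact intervals $I^+\subset(0,\infty)$, $I^-\subset(-\infty,0)$ and a $C^1$-map $\alpha\mapsto(U_\alpha,\kappa(\alpha))\in(C_0^1\cap H^1)\times\R$ on $I:=I^+\cup I^-$, with $U_\alpha$ radial, such that
\[
-\Delta U_\alpha+U_\alpha=H_\alpha:=f(U_\alpha)+\kappa(\alpha)\chi,\qquad U_\alpha(0)=\alpha,
\]
and the following statements hold.
\begin{enumerate}
\item[(a)] $\kappa$ has nonzero values of opposite signs at the endpoints of $I^+$, and also at those of $I^-$.
\item[(b)] $\alpha U_\alpha>0$, and $|U_\alpha|+|\nabla U_\alpha|\leq C_\beta\e^{-\beta|x|}$ for every $\beta<1$.
\item[(c)] Lemma~\ref{lem:linear} holds for $U=U_\alpha$, and $\int\chi\,x\cdot\nabla U_\alpha\neq0$.
\item[(d)] $A(\alpha):=\int\e^{x\cdot\be_1}H_\alpha$ is continuous and has the sign of $\alpha$.
\end{enumerate}
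\end{proposition}

\begin{proof}
We construct $I^+$. The map $U\mapsto U(0)$ embeds the compact set $K^+$ in $\R$. Let $I_0=[\alpha_0,\alpha_1]$ be a connected component of its image. It may be a single point. On radial functions in $C_0^1\cap H^1$ consider the $C^1$-map
\[
(u,\kappa)\mapsto\bigl(u-\Gamma*(f(u)+\kappa\chi),\,u(0)\bigr).
\]
Its derivative at $(U,0)$, $U\in K^+$, is a compact perturbation of the identity. By Lemma~\ref{lem:linear} it is invertible. So the solutions with $U(0)\in I_0$ lie on a $C^1$-curve $(U_\alpha,\kappa(\alpha))$, defined for $\alpha$ near $I_0$.

For such $\alpha$ we have $U_\alpha>0$ if $|x|\leq\rho+1$ and $|U_\alpha|<\delta$ if $|x|\geq\rho$. The maximum principle gives (b). Problem \eqref{aug} defines a Fredholm operator of index $0$ on $C_0^1\times\R^{1+N}$, so (c) holds near $I_0$ by continuity. The function $A$ is continuous by (b) and (H1). If $\alpha\in I_0$, the maximum principle gives $U_\alpha\geq c_\beta\e^{-\beta|x|}$ for every $\beta>1$. Since $U_\alpha=\Gamma*H_\alpha$, Lemma~\ref{lem:conv} yields $A(\alpha)>0$. So (d) holds near $I_0$.

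It remains to show that $\kappa$ takes both signs in every neighborhood of $I_0$. This is clear if $\kappa'\neq0$ somewhere in $I_0$. Assume therefore that $\kappa=\kappa'=0$ on $I_0$, and put $y(\alpha):=J(U_\alpha)-J_0$. Then
\[
y'=\kappa g,\qquad g(\alpha):=\int\chi\,\partial_\alpha U_\alpha.
\]
For $\alpha\in I_0$ the function $\partial_\alpha U_\alpha$ is a nontrivial decaying radial solution of the homogeneous linearized equation. By the maximum principle it has no zero in $\{|x|\geq\rho\}$. Hence $g$ has a fixed sign and is bounded away from $0$ near $I_0$.

Testing the equation with $x\cdot\nabla U_\alpha$ and with $U_\alpha$ gives $P(U_\alpha)=O(|\kappa|)$ and $J'(U_\alpha)U_\alpha=O(|\kappa|)$. On $I_0$ we have $P'(U_\alpha)U_\alpha=-2\int|\nabla U_\alpha|^2<0$. So there is $t=O(|\kappa|)$ with $P((1+t)U_\alpha)=0$, and then $J_0\leq J((1+t)U_\alpha)\leq J(U_\alpha)+C\kappa^2$. Therefore
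\begin{equation}\label{ode}
y\geq-C\,y'^2\qquad\text{near }I_0.
\end{equation}

Suppose that $y'\leq0$ on some interval $[\alpha_1,\alpha_1+\varepsilon]$. If $y(\alpha)=0$ at a point $\alpha>\alpha_1$ of it, then $y$ and $\kappa$ vanish on $[\alpha_1,\alpha]$, contrary to the maximality of $I_0$. So $y<0$ there, and \eqref{ode} gives $(\sqrt{-y})'\geq c>0$. Thus $-y\geq c^2(\alpha-\alpha_1)^2$. This contradicts $y'=o(\alpha-\alpha_1)$. Hence $y'>0$ at points arbitrarily close to $\alpha_1$ on its right. In the same way, $y'<0$ at points arbitrarily close to $\alpha_0$ on its left. Two such points serve as the endpoints of $I^+$.
\end{proof}

\section{Asymptotics of the interaction}\label{sec:inter}

\subsection{Superposition of profiles}

Take finitely many points $x_i\in\R^N$ and parameters $\alpha_i\in I$. Put
\[
L:=\min_{i\neq j}|x_i-x_j|,\quad U_i:=U_{\alpha_i}(\cdot-x_i),\quad\chi_i:=\chi(\cdot-x_i),\quad W:=\sum_iU_i.
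\]
All constants in this section are independent of the $x_i$, of the $\alpha_i$, and of their number.

\begin{proposition}\label{prop:red}
For large $L$ there are $u\in C_0^1$, $b_i\in\R$ and $c_i\in\R^N$, depending continuously on the points and parameters, such that
\begin{equation}\label{red}
-\Delta u+u=f(u)+\sum_i\bigl(b_i+c_i\cdot(x-x_i)\bigr)\chi_i,\qquad u(x_i)=\alpha_i,\quad\nabla u(x_i)=0,
\end{equation}
and
\begin{equation}\label{small}
\|u-W\|_{C^1}+\max_i\bigl(|b_i-\kappa(\alpha_i)|+|c_i|\bigr)\leq C\e^{-L/4}.
\end{equation}
\end{proposition}

\begin{proof}
Let $h$ be continuous and vanish at infinity. We claim that solutions $\phi\in C_0^1$ of
\[
-\Delta\phi+\phi-f'(W)\phi=h+\sum_i\bigl(b_i+c_i\cdot(x-x_i)\bigr)\chi_i
\]
satisfy, for large $L$,
\begin{equation}\label{apriori}
\|\phi\|_{C^1}+\max_i(|b_i|+|c_i|)\leq C\Bigl(\|h\|_\infty+\max_i\bigl(|\phi(x_i)|+|\nabla\phi(x_i)|\bigr)\Bigr).
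\end{equation}
Otherwise there is a sequence with $L\to\infty$ and $\|\phi\|_\infty+\max_i(|b_i|+|c_i|)=1$, along which the data on the right tend to $0$. Translate any one of the points to the origin. Every limit then solves \eqref{aug} for some $U_\alpha$, and vanishes by Proposition~\ref{prop:curve}(c). So $\max_i(|b_i|+|c_i|)\to0$, and $\phi\to0$ uniformly on $\bigcup_iB_R(x_i)$ for each $R$. Outside this set $|f'(W)|\leq1/2$ if $R$ is large. Since $\int\Gamma=1$, we get $\|\phi\|_\infty\leq\frac12\|\phi\|_\infty+o(1)$, a contradiction.

The linear problem with prescribed $\phi(x_i)$ and $\nabla\phi(x_i)$ is Fredholm of index $0$, so \eqref{apriori} makes it uniquely solvable. If $x_i$ is the point closest to $x$, then $\sum_{j\neq i}(|U_j|+|\nabla U_j|)(x)\leq C\e^{-L/4}$. Hence $(u,b_i,c_i)=(W,\kappa(\alpha_i),0)$ solves \eqref{red} up to errors which are uniformly $O(\e^{-L/4})$. The map $\phi\mapsto f(W+\phi)-f(W)-f'(W)\phi$ has an arbitrarily small Lipschitz constant on small balls in the supremum norm. The contraction principle with parameters completes the proof.
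\end{proof}

\subsection{The forces}

We define the \emph{force} on the $i$th bump by
\[
\cF_i:=\int\bigl(b_i+c_i\cdot(x-x_i)\bigr)\chi_i\,\nabla u.
\]

\begin{proposition}\label{prop:force}
There is $\eta>0$ such that, for large $L$,
\[
\cF_i=\sum_{j\neq i}A(\alpha_i)A(\alpha_j)\Psi(|x_j-x_i|)\frac{x_j-x_i}{|x_j-x_i|}+O(\e^{-(1+\eta)L}).
\]
\end{proposition}

\begin{proof}
Choose $\beta<1$ such that $\tau:=(1+\sigma)\beta$ satisfies $\beta+\tau>2$. Fix $1<\tau''<\tau'<\tau$. The number $\eta>0$ may decrease from line to line.

Let $D(x):=\min_j|x-x_j|$. Outside balls of a fixed radius about the $x_j$, compare $u$ with a multiple of $\sum_j\e^{-\beta'|x-x_j|}$, where $\beta<\beta'<1$. This gives $|u|\leq C\e^{-\beta D}$. So $h:=-\Delta u+u$ satisfies $|h|\leq C\e^{-\tau D}$. Let $h_j$ be the restriction of $h$ to $B_j:=B_{L/2}(x_j)$, extended by $0$, and let $h_*:=h-\sum_jh_j$. With $\mathbf n$ the exterior normal,
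\[
\cF_i=\int_{B_i}(h-f(u))\nabla u=\sum_j\int h_i\,\nabla\Gamma*h_j+\int h_i\,\nabla\Gamma*h_*-\int_{\partial B_i}F(u)\mathbf n.
\]
The term $j=i$ vanishes because $\nabla\Gamma$ is odd. The boundary integral is of order $L^{N-1}\e^{-(\beta+\tau)L/2}$. By Lemma~\ref{lem:conv},
\[
\Bigl|\int h_i\,\nabla\Gamma*h_*\Bigr|=\Bigl|\int h_*\,\nabla\Gamma*h_i\Bigr|\leq C\e^{-\tau L/2}\int_{|x|>L/2}\e^{-|x|}\leq C\e^{-(1+\eta)L}.
\]
Put $\bar h_j:=H_{\alpha_j}(\cdot-x_j)$. By \eqref{small},
\[
|h_j-\bar h_j|\leq C\min\{\e^{-L/4},\e^{-\tau|x-x_j|}\}\leq C\e^{-\eta L}\e^{-\tau'|x-x_j|}\qquad\text{in }\R^N.
\]
Replacing $h_i,h_j$ by $\bar h_i,\bar h_j$ therefore changes the $j$th term by $O(\e^{-\eta L}\e^{-|x_i-x_j|})$. The new term is $(\nabla\Gamma*H)(x_i-x_j)$, where $H:=H_{\alpha_i}*H_{\alpha_j}$. This function is radial, $|H|\leq C\e^{-\tau'|x|}$, and $\int\e^{x\cdot\be_1}H=A(\alpha_i)A(\alpha_j)$. By Lemma~\ref{lem:conv} the new term equals
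\[
A(\alpha_i)A(\alpha_j)\nabla\Gamma(x_i-x_j)+O(\e^{-\tau''|x_i-x_j|}).
\]
Since the points are $L$-separated, $\sum_{j\neq i}\e^{-|x_i-x_j|}\leq C\e^{-L}$, and the errors can be summed.
\end{proof}

\begin{lemma}\label{lem:balance}
Let $L$ be large and $b_i=0$ for all $i$. Then $|c_i|\leq C|\cF_i|$, and every $Y\in\mathfrak k$ satisfies
\[
\Bigl|\sum_i\cF_i\cdot Y(x_i)\Bigr|\leq C|\nabla Y|\sum_i|\cF_i|.
\]
\end{lemma}

\begin{proof}
By \eqref{small}, $\cF_i=\frac1Nc_i\int\chi\,x\cdot\nabla U_{\alpha_i}+o(|c_i|)$. So the first claim follows from Proposition~\ref{prop:curve}(c). Testing \eqref{red} with $Y\cdot\nabla u$ gives
\[
\sum_i\int c_i\cdot(x-x_i)\,\chi_i\,Y\cdot\nabla u=0.
\]
On the support of $\chi_i$ we have $Y=Y(x_i)+O(|\nabla Y|)$. This proves the second claim.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{The finite dimensional problem}

We must choose points and parameters for which all $b_i$ and $\cF_i$ vanish. Fix
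\[
M>\max_{\alpha,\alpha'\in I}\bigl|\log|A(\alpha)A(\alpha')|\bigr|
\]
and a network as in Proposition~\ref{prop:net}. For large $\ell$ choose pairwise distinct even integers
\begin{equation}\label{ne}
n_e=\lambda_e\bigl(\ell^2+\ell\log|T_e|\bigr)+O(1).
\end{equation}
Subdivide each edge by \emph{nodes} $(e,0),\dots,(e,n_e)$, where $(e,0)=e^-$ and $(e,n_e)=e^+$. Consecutive nodes are called \emph{neighbors}. To the node $i=(e,j)$ assign the interval $I_i:=I^-$ if $T_e<0$ and $j$ is odd, and $I_i:=I^+$ otherwise. This is consistent at the vertices because the $n_e$ are even. For $\alpha\in\prod_iI_i$ the numbers
\[
a_{e,j}:=A(\alpha_{e,j-1})A(\alpha_{e,j})
\]
have the sign of $T_e$.

For a small $\varepsilon>0$, independent of $\ell$, let $\mathcal C$ be the set of families $y=(y_i)$ of points in $\R^N$, indexed by the nodes, with
\[
|y_{e,j}-y_{e,j-1}-\nu_e|\leq\varepsilon\quad\text{for all }e,j,\qquad|y_v-\ell^2p_v|\leq\varepsilon\ell^2\quad\text{for all vertices }v.
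\]
For large $\ell$ this set is nonempty, compact and convex.

\begin{lemma}\label{lem:sep}
There is $\vartheta>1$ such that, for small $\varepsilon$ and large $\ell$, we have $|y_i-y_j|\geq\vartheta$ whenever $y\in\mathcal C$ and the distinct nodes $i,j$ are not neighbors.
\end{lemma}

\begin{proof}
On one edge the distance is at least $2(1-\varepsilon)$. Each node lies within $C\varepsilon\ell^2$ of its segment dilated by $\ell^2$, so nodes on disjoint edges are at a distance of order $\ell^2$. Finally, let the nodes lie $m,m'\geq1$ steps from a common vertex, on edges with outgoing directions $\nu,\nu'$. The angle condition gives $|\nu-\nu'|>1$, and
\[
|m\nu-m'\nu'|^2=(m-m')^2+mm'|\nu-\nu'|^2\geq\max\bigl\{|\nu-\nu'|^2,\tfrac14(m+m')^2\bigr\}.
\]
So their distance is at least $|m\nu-m'\nu'|-\varepsilon(m+m')\geq(1-2\varepsilon)|\nu-\nu'|$.
\end{proof}

We fix $\varepsilon$ so small that, in addition, $1+\varepsilon<\vartheta$ and $(1+\eta)(1-\varepsilon)>1$. To each point
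\[
(y,\xi,\alpha)\in\mathcal D:=\mathcal C\times[-\tfrac12,\tfrac12]\times\prod_iI_i
\]
we associate $r:=(1+\xi)\ell$, the points $x_i:=ry_i$, and the function $u$ of Proposition~\ref{prop:red}.

\begin{proposition}\label{prop:solve}
For every large $\ell$ there is a point of $\mathcal D$ at which $u$ solves \eqref{P}.
\end{proposition}

\begin{proof}
We divide all forces by $\Psi(r)=\e^{-r+o(r)}$. In Proposition~\ref{prop:force}, the node $(e,j)$ then contributes to the force on $(e,j-1)$ the vector
\begin{equation}\label{bond}
a_{e,j}\frac{\Psi(r|z|)}{\Psi(r)}\frac z{|z|},\qquad z=y_{e,j}-y_{e,j-1},
\end{equation}
and it receives the opposite one. Let $E_i$ be $\cF_i/\Psi(r)$ minus the contributions of the neighbors of $i$. The $E_i$ are continuous on $\mathcal D$. By Proposition~\ref{prop:force} and Lemma~\ref{lem:sep}, $|E_i|\leq\e^{-c\ell}$ for some $c>0$.

Let $\zeta_{e,j}$ be the inverse of \eqref{bond} as a function of $z\neq0$. Since $(\log\Psi)'\to-1$, we have
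\begin{equation}\label{zeta}
\zeta_{e,j}(\Phi)=\operatorname{sgn}(T_e)\frac\Phi{|\Phi|}\Bigl(1+\frac{\log|a_{e,j}|-\log|\Phi|+o(1)}r\Bigr)
\end{equation}
for $\Phi$ near $T_e\nu_e$. Here $o(1)$ tends to $0$ in $C^1$ as $\ell\to\infty$, uniformly on $\mathcal D$.

\smallskip
\emph{Step 1. An auxiliary system.} Fix $(y,\xi,\alpha)\in\mathcal D$, and regard $r$, $a_{e,j}$ and $E_i$ as constants. For $(q,\mu,S,\theta,X)$ as in Lemma~\ref{lem:M} put
\begin{equation}\label{Phi}
\Phi_{e,j}:=S_e\mu_e-\sum_{0<m<j}E_{e,m},\qquad1\leq j\leq n_e,
\end{equation}
and consider the equations
\begin{gather}
(dq)_e=\ell^{-2}\sum_{j=1}^{n_e}\zeta_{e,j}(\Phi_{e,j})+\theta T_e\mu_e,\label{aux1}\\
\sum_{e^+=v}\Phi_{e,n_e}-\sum_{e^-=v}\Phi_{e,1}-E_v=X(p_v).\label{aux2}
\end{gather}
By \eqref{ne} and \eqref{zeta}, this system differs from $\mathcal M=0$ by $O(1/\ell)$ in $C^1$ on a fixed neighborhood of $(p,\nu,T,0,0)$. By Lemma~\ref{lem:M}(a) it has a locally unique solution, at distance $O(1/\ell)$ from that point. The solution depends continuously on $(y,\xi,\alpha)$. Define $y'$ by
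\[
y'_v:=\ell^2q_v,\qquad y'_{e,j}-y'_{e,j-1}:=\zeta_{e,j}(\Phi_{e,j})+\frac{\ell^2}{n_e}\theta T_e\mu_e.
\]
This is consistent by \eqref{aux1}. The increments are $\nu_e+O(1/\ell)$, so $y'\in\mathcal C$.

\smallskip
\emph{Step 2. The sign of $\theta$.} Let $m_e$ be the mean of $\log|a_{e,j}|$ over $j$. Then $|m_e|\leq M$. Pair \eqref{aux1} with $T\nu$. The left-hand side gives $0$. Each $\zeta_{e,j}(\Phi_{e,j})$ forms an angle $O(1/\ell)$ with $\nu_e$, and so
\[
0=\sum_eT_e\lambda_e\Bigl(1+\frac{\log|T_e|}\ell\Bigr)\Bigl(1+\frac{m_e-\log|T_e|}r\Bigr)+\theta|T|^2+o(1/\ell).
\]
Using \eqref{virial} and $r/\ell=1+\xi$ we obtain
\[
-r|T|^2\theta=\xi\sum_eT_e\lambda_e\log|T_e|+\sum_eT_e\lambda_em_e+o(1).
\]
By \eqref{unequal}, $\theta$ has one strict sign on the face $\xi=\frac12$ of $\mathcal D$ and the opposite one on the face $\xi=-\frac12$. By \eqref{small} and Proposition~\ref{prop:curve}(a), the same is true of $b_i$ on the two faces $\alpha_i\in\partial I_i$.

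\smallskip
\emph{Step 3. A fixed point.} Consider the continuous map of $\mathcal D$ into itself given by
\[
(y,\xi,\alpha)\mapsto\bigl(y',\ \Pi(\xi\pm\theta),\ (\Pi(\alpha_i\pm b_i))_i\bigr).
\]
Here $\Pi$ is the nearest point projection onto the relevant interval. Each sign is chosen so that the increment points into that interval at both endpoints. Brouwer's theorem provides a fixed point. At this point neither $\xi$ nor any $\alpha_i$ is an endpoint. Hence $\theta=0$, $b_i=0$ for all $i$, and $y'=y$.

The vectors \eqref{bond} are therefore the $\Phi_{e,j}$. By \eqref{Phi}, $\cF_i=0$ at every node which is not a vertex. By \eqref{aux2}, $\cF_v=-\Psi(r)X(p_v)$ at the vertices. Apply Lemma~\ref{lem:balance} to $Y(x):=X(x/(\ell^2r))$, for which $Y(x_v)=X(q_v)$. It gives
\[
|\langle X(p),X(q)\rangle|\leq C\ell^{-3}|X|^2.
\]
The network is spanning and $q=p+O(1/\ell)$, so the left-hand side is at least $c|X|^2$. Thus $X=0$ for large $\ell$. Now all $\cF_i$ vanish, and so do all $c_i$, by Lemma~\ref{lem:balance}. By elliptic regularity $u$ is a classical solution of \eqref{P}.
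\end{proof}

\subsection{The proof of Theorems \ref{thm:existence} and \ref{thm:converse}}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $u$ be the solution given by Proposition~\ref{prop:solve}. It changes sign because some $T_e$ is negative. Its number of bumps is of order $\ell^2$, so $\|\nabla u\|_{L^2}\to\infty$ as $\ell\to\infty$, by \eqref{small}.

Let $\Theta$ be an isometry with $|u\circ\Theta|=|u|$. By \eqref{red}, $\Theta x_i$ is a critical point of $u$ and $|u(\Theta x_i)|=|\alpha_i|\geq c>0$. Hence $\Theta x_i\in B_R(x_j)$ for some $j$, with $R$ independent of $\ell$. For any sequence $\ell\to\infty$ and any choice of $j$, a subsequence of $u(\cdot+x_j)$ converges in $C^2_{\mathrm{loc}}$ to some $U_\alpha$ with $\kappa(\alpha)=0$. This is a radial solution of one sign. Its only critical point is $0$, and $U_\alpha''(0)\neq0$. So for large $\ell$ the only critical point of $u$ in $B_R(x_j)$ is $x_j$, and $\Theta$ permutes the points $x_i$.

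Neighbors are at distance at most $(1+\varepsilon)r$, and all other pairs are at distance at least $\vartheta r$. So $\Theta$ induces an automorphism of the subdivided graph. It permutes the original vertices, which are the nodes with at least three neighbors. It maps each edge to itself, because the $n_e$ are distinct. A vertex is the only common node of its edges, so $\Theta$ fixes every $x_v$. These points do not lie in a hyperplane. Hence $\Theta$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Replacing $f(s)$ by $-f(-s)$ if necessary, we assume that $G\leq0$ on $[0,\infty)$. It suffices to show that every solution satisfies $u\leq0$. The strong maximum principle and \cite{GNN,LN} then give the result.

Suppose that $m:=\max u>0$. If $G(m)=0$, then $G'(m)=0$, and the strong maximum principle gives $u\equiv m$, which is impossible. So $G(m)<0$. Let $s_0$ be the largest zero of $G$ in $[0,m)$. Then $G'(s_0)=0$, and the increasing function
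\[
Z(s):=\int_m^s\frac{\mathrm{d}t}{\sqrt{-2G(t)}}
\]
tends to $-\infty$ as $s\downarrow s_0$. It is defined up to slightly beyond $m$. Its inverse $w$ solves $-w''+w=f(w)$.

Put $v(x):=Z(u(x))-x\cdot\be_1$ on $\{u>s_0\}$. We claim that the sets $\{v\geq t\}$ are compact. If $s_0>0$, this holds because $\{u\geq s_0\}$ is bounded. If $s_0=0$, then $Z(s)=\log s+O(1)$ by (H1). Moreover, $u=\Gamma*f(u)$ and $|f(u)|\leq C\e^{-\tau|x|}$ for some $\tau>1$. Thus
\[
\e^{|x|}|u(x)|\leq C\int\e^{|x-y|}\Gamma(x-y)\e^{-(\tau-1)|y|}\,\mathrm{d}y\to0\qquad\text{as }|x|\to\infty,
\]
which proves the claim in this case too.

So $v$ attains its maximum $t_0$ on a nonempty compact set. Near a point of this set we have $u(x)\leq w(x\cdot\be_1+t_0)$, with equality at that point. Both sides solve the same equation, so they agree nearby, by the strong maximum principle. The set of maximum points is therefore also open in $\R^N$. This is a contradiction.
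\end{proof}

\end{document}
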